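# Model checking linear recurrence sequences is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a non-degenerate integer linear recurrence sequence $(u_n)$ for which the first-order theory of $(\mathbb N,<,\{n:u_n>0\})$ is undecidable. We also give a fixed recurrence and a fixed regular pattern of signs whose occurrence cannot be decided from the initial values. The model-checking problem for a single orbit of a rational linear dynamical system is undecidable in dimension four, which is optimal. Finally, we determine exactly which rational systems have a decidable theory for every choice of semialgebraic predicates. All results are unconditional.

## 1. Introduction

The Skolem, Positivity and Ultimate Positivity Problems each ask whether the sequence of signs of a linear recurrence sequence (LRS) has a particular property. Neumann [15] showed that all three can be decided on instances whose answer is stable under perturbation. The exact problems are open.

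All three are special cases of the *model-checking problem for linear dynamical systems* [7, 8]. Its input consists of:

- a matrix $M\in\mathbb Q^{d\times d}$ and a point $s\in\mathbb Q^d$;
- semialgebraic sets $S_1,\dots,S_r\subseteq\mathbb R^d$, which we always take to be defined over $\mathbb Q$;
- a sentence of monadic second-order logic (MSO).

The question is whether the sentence holds in the *orbit structure*
$$(\mathbb N,<,\{n:M^ns\in S_1\},\dots,\{n:M^ns\in S_r\}).$$
First-order sentences over this structure are effectively equivalent to formulas of linear temporal logic (LTL) [5].

### Previous results

An LRS is *simple* if it has no repeated characteristic root. It is *non-degenerate* if no quotient of distinct characteristic roots is a root of unity.

- Model checking is decidable for $d\le3$. This was proved by Karimov, Ouaknine and Worrell for LTL [12], and by Karimov et al. for MSO [10].
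- Almagor, Karimov, Kelmendi, Ouaknine and Worrell [3] proved that **the sign sequence of every fixed simple rational LRS has a decidable MSO theory**. They also proved that prefix-independent MSO properties are decidable when the simple LRS is part of the input. See [4] for extensions.
- For diagonalisable $M$, model checking reduces to Positivity for simple LRS [7].
- For $d\ge4$, a decision procedure was known to entail breakthroughs in Diophantine approximation [8]. This did not exclude its existence.

Related undecidability results use additional freedom, such as an infinite set of starting points [9], or a logic with addition or a function symbol [11]. To my knowledge, undecidability of model checking for a single orbit was not known in any dimension.

### New results

**Theorem A.**

1. There is a non-degenerate integer LRS $(u_n)$ such that the first-order theory of $(\mathbb N,<,\{n:u_n>0\})$ is undecidable.
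2. There are a fixed non-degenerate integer recurrence relation and a fixed regular language $\Lambda\subseteq\{+,-\}^*$ for which the following problem is $\Sigma_1$-complete: given integer initial values, does the sign sequence contain a factor (a contiguous subword) in $\Lambda$? It is also undecidable whether such factors start at infinitely many positions.

Thus both theorems of [3] fail without simplicity.

**Theorem B.** Let
$$M=\begin{pmatrix}1&0&0&0\\1&1&0&0\\0&0&3/5&-4/5\\0&0&4/5&3/5\end{pmatrix},\qquad s=\begin{pmatrix}1\\0\\1\\0\end{pmatrix}.$$

1. There is a fixed polynomial $P$ such that LTL model checking of this orbit, with the single predicate $P>0$, is undecidable.
2. Given disjoint semialgebraic sets $A,B,C$, it is undecidable whether some three consecutive visits of this orbit to $A\cup B\cup C$ are to $A$, $B$, $A$, in that order.

Together with [10], this shows that model checking in dimension $d$ is decidable if and only if $d\le3$.

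**Theorem C.** Let $M\in\mathbb Q^{d\times d}$ and $s\in\mathbb Q^d$. Let $\mu$ be the monic polynomial of least degree with $\mu(M)s=0$. The following are equivalent.

1. Every orbit structure of $(M,s)$ has a decidable MSO theory.
2. Every orbit structure of $(M,s)$ has a decidable first-order theory.
3. All nonzero roots of $\mu$ are simple, or all nonzero roots of $\mu$ have argument in $\pi\mathbb Q$.

The last result concerns the exact version of the problem that Agrawal, Akshay, Genest and Thiagarajan solved approximately [1].

**Corollary D.** There are a fixed finite Markov chain with positive rational transition probabilities, a fixed rational initial distribution, and a fixed rational $c$ with the following property. LTL model checking of the sequence of distributions, with the single predicate "state 1 has probability greater than $c$", is undecidable.

These results do not settle the Skolem, Positivity or Ultimate Positivity Problems themselves. The recurrences in Theorem A have very large order, which I have not tried to minimise.

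### Method

Section 2 encodes Hilbert's tenth problem by finitely many conditions of the form "$g(Y)$ is close to an integer". Here $Y$ is a single real variable and each $g$ is a Laurent polynomial. Reductions to one real variable go back to Richardson [16] and Laczkovich [13], who use nested sines. Our conditions involve no nesting and can be checked one at a time.

Section 3 checks them along an orbit. We take $Y$ to be a small power of the time, so it is almost constant over long intervals. We then observe an irrational rotation in a slowly turning frame. When the apparent frequency is very close to a fraction $p/q$, one period displays $q$ equally spaced points, which serve as a ruler. A finite automaton can certify that it is seeing a ruler, and that each $g(Y)$ lies near a mark. Approximating a slowly varying slope by rationals is a standard device in lattice-point counting [6].

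**Notation.** $\|x\|$ is the distance from $x$ to $\mathbb Z$. We write $f\ll g$ for $f=O(g)$, and $f\asymp g$ if $f\ll g\ll f$. The coefficient of $T^j$ in a series $U$ is $[T^j]U$.

## 2. Hilbert's tenth problem in one real variable

Fix a $\Sigma_1$-complete set $W$ of positive integers. By the Davis–Putnam–Robinson–Matiyasevich theorem [14], $W$ is Diophantine over $\mathbb Z$. Introduce variables for intermediate products and homogenise. This gives $m\ge2$ and finitely many nonzero integral quadratic forms
$$\Phi(v)=\sum_{1\le i\le j\le m}\varphi_{ij}v_iv_j$$
such that $W=\{v_1: v\text{ is a solution}\}$. Here a *solution* is a vector $v\in\mathbb Z^m$ with $v_m=1$ at which all the forms vanish.

Put
$$k_i=4^{i-1},\quad S=\{k_1,\dots,k_m\},\quad K=2k_m+3,\quad H=K!,\quad \kappa=3^{-K}.$$
The sums $k_i+k_j$ with $i\le j$ are distinct. Reduction modulo 3 shows that neither $k_i+k_j$ nor $k_i+k_j+1$ belongs to $S$. Define
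$$g_k(Y)=\frac{Y^k}{kH},\qquad G_\Phi=\sum_{i<j}\varphi_{ij}\,g_{k_i+k_j}+2\sum_i\varphi_{ii}\,g_{2k_i}.$$

A *test* is a pair $(g,\gamma)$, standing for the condition $\|g(Y)\|\le Y^{-\gamma}$. Let $\mathcal T$ consist of the following tests:

- **(T1)** $(g_k,\,1-\kappa)$ for $k\in S$;
- **(T2)** $(g_k,\,4/3)$ for $1\le k\le K$ with $k\notin S$;
- **(T3)** $(g_{k_m}-1/Y,\,4/3)$;
- **(T4)** $(G_\Phi,\,7/3)$ for each form $\Phi$.

For an integer $e\ge1$, let $\mathcal T_e$ be $\mathcal T$ together with the *extra test* $(g_1-e/Y,\,4/3)$. For large $Y$, every test function satisfies
$$Y\ll|g(Y)|\ll Y^K,\qquad |g'(Y)|\ll Y^{K-1}.\tag{1}$$
These bounds are uniform in $e$ as long as $Y\ge e^3$.

Let $N_1,N_2$ be the integers nearest to $g_1(Y),g_2(Y)$. We say that $Y$ *encodes* $e$ if
$$N_2=\tfrac H2N_1^2+e\qquad\text{and}\qquad 1\le e<N_1.$$

**Proposition 1.**

(a) There is a constant $Y_0$ with the following property. If $Y\ge Y_0$ and $\|g(Y)\|\le2Y^{-\gamma}$ for all $(g,\gamma)\in\mathcal T$, then $Y$ encodes an element of $W$. If also $Y\ge e^3$ and the same inequality holds for the extra test of $\mathcal T_e$, then that element is $e$.

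(b) Let $e\in W$. For all large multiples $a$ of $H$ there are real numbers $Y_a=a+O(1/a)$ that encode $e$ and satisfy $\|g(Y_a)\|=o(Y_a^{-\gamma})$ as $a\to\infty$, for all $(g,\gamma)\in\mathcal T_e$.

### Formal identities

For a real polynomial $U(T)=1+\sum_{j\ge2}y_jT^j$, put $y_1=0$ and
$$c_{k,j}=\tfrac1k[T^j]U^k,\qquad x_k=c_{k,k+1}.$$
For $j\ge1$, the quantity $k(c_{k,j}-y_j)$ is an integer polynomial in $y_2,\dots,y_{j-1}$. Each of its monomials has degree at least two, and has weight $j$ when $y_i$ is given weight $i$. Since $k\mid H$ for $k\le K$, we obtain
$$y_2,\dots,y_{j-1}\in H\mathbb Z\ \Longrightarrow\ c_{k,j}\in y_j+H\mathbb Z\qquad(1\le k\le K,\ j\ge1).\tag{2}$$

We also have
$$c_{k,k+2}=x_{k+1}-\tfrac12\sum_{\substack{i+j=k\\ i,j\ge1}}x_ix_j.\tag{3}$$
This is an instance of Lagrange inversion. Let $a=Y+\sum_{i\ge1}z_iY^{-i}$ be the formal inverse of $Y=aU(1/a)$. Write $\operatorname{Res}$ for the coefficient of the power $-1$. It is invariant under this change of variable and vanishes on derivatives. So for $l\ge1$,
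$$c_{k,k+l}=\operatorname{Res}\frac{Y^k}{k}a^{l-1}\,da=-\operatorname{Res}\frac{a^l}{l}Y^{k-1}\,dY=-\frac1l[Y^{-k}]\,a^l.$$
The case $l=1$ gives $x_k=-z_k$, and the case $l=2$ then gives (3).

If $a\in H\mathbb Z$ is nonzero and $Y=aU(1/a)$, then
$$g_k(Y)=\frac1H\sum_{j\ge0}c_{k,j}\,a^{k-j}.\tag{4}$$
For $k\le K$, the term with $j=0$ is the integer $a^k/(kH)$.

Suppose now that $x_{k_i}=Hv_i$ for all $i$, and that $x_k=0$ for all other $k\le K-2$. Take $k=k_i+k_j$. Then $x_k=x_{k+1}=0$. By (3), $c_{k,k+2}$ equals $-H^2v_iv_j$ if $i<j$, and $-H^2v_i^2/2$ if $i=j$. Hence the expansion of $G_\Phi$ obtained from (4) satisfies
$$[a^{-1}]G_\Phi=0,\qquad [a^{-2}]G_\Phi=-H\Phi(v).\tag{5}$$

### Proof of Proposition 1(b)

Take a solution $v$ with $v_1=e$. By (2), we can choose $y_2,\dots,y_{K+1}\in H\mathbb Z$ successively so that $x_{k_i}=Hv_i$ and $x_k=0$ for all other $k\le K$. Let $U$ be the resulting polynomial and put $Y_a=aU(1/a)$.

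By (2), the terms of (4) with $j\le k$ are integers. Hence, modulo 1,
$$g_k(Y_a)\equiv \frac{x_k}{Ha}+\frac{c_{k,k+2}}{Ha^2}+O(a^{-3}).$$
Thus $\|g(Y_a)\|$ is $O(a^{-1})$ for (T1). It is $O(a^{-2})$ for (T2), (T3) and the extra test. By (5), it is $O(a^{-3})$ for (T4).

Finally, $y_2=x_1=Hv_1$, so
$$g_1(Y_a)=\frac aH+o(1),\qquad g_2(Y_a)=\frac{a^2}{2H}+v_1+o(1).\tag{6}$$
Therefore $Y_a$ encodes $e$ when $a$ is large. ∎

### Proof of Proposition 1(a)

Implied constants in this proof depend only on the forms $\Phi$. Put $Z=Y^\kappa$, so that $Z^{K+1}\le Y^{1/3}$. Tests (T1) and (T2) give $\|g_k(Y)\|\le2Z/Y$ for all $k\le K$. Let $a$ be the multiple of $H$ nearest to $Y$.

We claim that for each $k=1,\dots,K$ we can write
$$\frac Ya=1+\sum_{j=2}^{k+1}y_ja^{-j},\qquad y_2,\dots,y_k\in H\mathbb Z,\quad y_{k+1}\in\mathbb R,\quad |y_j|\ll Z^j.\tag{7}$$
For $k=1$ this follows from $|Y-a|\ll Z/a$.

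Suppose (7) holds for $k-1$, and call its last coefficient $\rho$. Apply (4) to that representation. The terms with $j<k$ are integers, and $c_{k,k}\in\rho+H\mathbb Z$, by (2). Weighted homogeneity gives $|c_{k,j}|\ll Z^j$, so the finitely many terms with $j>k$ contribute $O(Z^{k+1}/a)$. The bound on $\|g_k(Y)\|$ therefore gives
$$\rho=y_k+y_{k+1}/a\qquad\text{with } y_k\in H\mathbb Z,\ |y_{k+1}|\ll Z^{k+1}.$$
Also $|y_k|\ll Z^k$. This proves the claim.

Now use (7) with $k=K$. For every $k\le K-2$ we obtain, modulo 1,
$$g_k(Y)\equiv\frac{x_k}{Ha}+\frac{c_{k,k+2}}{Ha^2}+O(Y^{-8/3}).$$
Here $x_k/H$ and $c_{k,k+2}/H$ are integers of size $O(Y^{1/3})$. In particular, the right-hand side is $o(1)$.

For $k\le K-2$ outside $S$, test (T2) gives $|x_k/H|\ll Y^{-1/3}$. Hence $x_k=0$ once $Y$ is large. Put $v_i=x_{k_i}/H\in\mathbb Z$. In the same way, (T3) gives $v_m=1$. By (5), test (T4) gives $|\Phi(v)|\ll Y^{-1/3}$, so $\Phi(v)=0$. Thus $v$ is a solution.

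The expansions (6) hold for $Y$, and $1\le v_1\ll Y^{1/3}$. So $Y$ encodes $v_1\in W$.

If $e\le Y^{1/3}$, then $g_1(Y)-e/Y\equiv(v_1-e)/a+O(Y^{-5/3})$ modulo 1. The extra test then forces $v_1=e$. ∎

## 3. Rulers in an irrational rotation

Let $\theta$ be any irrational real number, and put $\zeta=e^{2\pi i\theta}$. We study the points
$$o_n=(n,\zeta^n)$$
on the cylinder $\{(t,z):t\in\mathbb R,\ |z|=1\}\subseteq\mathbb R^3$.

### The predicates

Put $L=4K+\tfrac{29}2$. Then $6L$ is an integer and $10L$ is an odd integer. For $t\ge2^{10L}$ define
$$Y=Y(t)=t^{1/(10L)},\qquad w=z\,\frac{Y+i}{Y-i},\qquad D=Y^{6L}\,\frac{\operatorname{Im}w}{1+\operatorname{Re}w},$$
with $D=\infty$ when $w=-1$. Write $D(n)$ for the value of $D$ at $o_n$. Then
$$D(n)=Y(n)^{6L}\tan\pi\Psi(n),\qquad \Psi(t)=\theta t+h(t),\qquad h(t)=\frac1\pi\arctan\frac1{Y(t)}.$$
Differentiation gives
$$h'(t)=-\frac{1}{10\pi L\,t\,(Y+1/Y)},\qquad 0<h''(t)\asymp\frac1{t^2Y}.\tag{8}$$

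We use the abbreviations
$$Q=\pi Y^{6L},\qquad X=Y^{K+1},\qquad \varepsilon=Y^{-K-4},\qquad \eta=Y^{1-L/2}.$$
They satisfy $X\varepsilon=Y^{-3}$ and $X\eta\le\varepsilon/Y$.

Define the following subsets of the part $t\ge2^{10L}$ of the cylinder:
$$A=\{|D|\le\varepsilon\},\qquad B=\{|D-1|\le\varepsilon\},$$
$$C=\Big(\{|D|\le\tfrac34\}\ \cup\bigcup_{(g,\gamma)\in\mathcal T}\{Y^{-\gamma}<|D-g(Y)|\le\tfrac34\}\Big)\setminus(A\cup B).$$
Define $C_e\supseteq C$ in the same way using $\mathcal T_e$. Finally, put
$$E_1=\{\tfrac12<D<g_1(Y)-\tfrac12\},\qquad E_2=\{\tfrac12<D<g_2(Y)+\tfrac12\},$$
$$J_1=\{|D-g_1(Y)|<\tfrac12\},\qquad J_2=\{|D-g_2(Y)|<\tfrac12\}.$$
All these sets are semialgebraic and independent of $\theta$. We say that a time $n$ lies in a set if $o_n$ does.

A *block* is a triple $n_0<n_1<n_2$ such that $n_0,n_2$ lie in $A$, $n_1$ lies in $B$, and no other time in $[n_0,n_2]$ lies in $A\cup B\cup C$. An *$e$-block* is defined with $C_e$ in place of $C$. Every $e$-block is a block.

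A block *has value $e$* if, among the times strictly between $n_0$ and $n_2$:

- **(V1)** the first time in $E_2$ lies in $J_1$;
- **(V2)** the first time in $E_1$ lies in $B$;
- **(V3)** exactly $e$ times in $E_1$ precede the first time in $J_2$.

These notions are first-order expressible using $<$ and the predicates, effectively in $e$.

**Theorem 2.** There is a constant $n^*$ such that the following hold for every irrational $\theta$ and every $e\ge1$.

(a) If some block with $n_0\ge n^*$ has value $e$, then $e\in W$.

(b) If there is an $e$-block with $n_0\ge\max(n^*,e^{30L})$, then $e\in W$.

(c) If $e\in W$, there are $e$-blocks of value $e$ with $n_0$ arbitrarily large.

In the proofs, $Y$ without an argument is one large number, and $Q,X,\varepsilon,\eta$ are computed from it. We consider only times $n$ with $Y(n)=Y(1+O(\eta))$. At such times,
$$|D(n)|\ge\tfrac12Q\,\|\Psi(n)\|,\tag{9}$$
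$$D(n)=x+O(\varepsilon/Y)\quad\text{if }\Psi(n)\equiv x/Q \pmod 1\text{ and }|x|\le2X,\tag{10}$$
$$g(Y(n))=g(Y)+O(Y^{-3})\quad\text{for each test function }g.\tag{11}$$
Inequality (9) follows from $|\tan\pi y|\ge\pi\|y\|$. Estimate (10) follows from $D(n)=x\,(1+O(\eta)+O(x^2/Q^2))$. Estimate (11) follows from (1).

### Proof of Theorem 2(a) and (b)

Take a block with $n_0$ large and put $Y=Y(n_0)$. Implied constants are independent of $\theta$ and $e$. Every time strictly inside the block has $|D|>3/4$, since $\{|D|\le 3/4\}\subseteq A\cup C$.

On $[n_0,n_0+2Q]$ we have $Y(t)=Y(1+O(Y^{-4L}))$, so (9)–(11) apply. By (8), on this interval $\Psi$ differs from its tangents and chords by $O(Q^2/n_0^2)=O(\varepsilon/Q)$.

**Step 1: the block is short.** By (9), $\|\Psi(n_0)\|\ll\varepsilon/Q$. Dirichlet's approximation theorem gives an integer $1\le j\le2Q$ with $\|j\Psi'(n_0)\|\le1/(2Q)$. By (10),
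$$|D(n_0+j)|\le\tfrac12+O(\varepsilon)\le\tfrac34.$$
Hence $q:=n_2-n_0$ satisfies $2\le q\le2Q$.

**Step 2: the block is a ruler.** Both $\Psi(n_0)$ and $\Psi(n_2)$ are within $O(\varepsilon/Q)$ of integers. Linear interpolation gives an integer $p$ such that
$$\Psi(n_0+j)\equiv pj/q+O(\varepsilon/Q)\pmod 1\qquad(0\le j\le q).$$
We have $\gcd(p,q)=1$, since otherwise an interior time would have $D=O(\varepsilon)$.

For $k\in\mathbb Z$, let $\tau(k)\in\{0,\dots,q-1\}$ be the solution of $p\,\tau(k)\equiv k\pmod q$. We call the time $n_0+\tau(k)$ *mark $k$*.

The time $n_1$ is mark $k$ for some $|k|\le q/2$. By (9) and (10), $kQ/q=1+O(\varepsilon)$, so $k\ge1$. If $k\ge2$, then mark 1 would be an interior time with $|D|\le\frac12+O(\varepsilon)$, which is impossible. Thus $k=1$ and $Q/q=1+O(\varepsilon)$.

Applying (9) and (10) again gives
$$\begin{aligned}D(n_0+\tau(k))&=k+O(Y^{-3})&&\text{if }|k|\le X,\\ |D(n_0+\tau(k))|&\ge X/3&&\text{if }X<|k|\le q/2.\end{aligned}\tag{12}$$

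**Step 3: the tests hold.** Let $(g,\gamma)\in\mathcal T$, and let $k$ be an integer nearest to $g(Y)$. By (1), $3\le|k|\le X$. Let $n$ be mark $k$. It lies outside $A\cup B$, and (11) and (12) give $|D(n)-g(Y(n))|\le3/4$.

Since $n$ is not in $C$, this distance is at most $Y(n)^{-\gamma}$. Therefore
$$\|g(Y)\|\le Y^{-\gamma}+O(Y^{-3})\le2Y^{-\gamma}.$$
By Proposition 1(a), $Y$ encodes some $v\in W$.

For an $e$-block with $n_0\ge e^{30L}$ we have $Y\ge e^3$. The same argument then applies to the extra test and gives $v=e$. This proves (b).

**Step 4: the value is $v$.** Suppose the block has value $e$. Both $\|g_1(Y)\|$ and $\|g_2(Y)\|$ are $o(1)$. So by (11) and (12), inside the block:

- $E_1$ consists of marks $1,\dots,N_1-1$;
- $E_2$ consists of marks $1,\dots,N_2$;
- $J_1$ and $J_2$ consist of marks $N_1$ and $N_2$, respectively.

Conditions (V1) and (V2) therefore say that
$$\tau(N_1)=\min_{1\le k\le N_2}\tau(k),\qquad \tau(1)=\min_{1\le k<N_1}\tau(k).$$

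We now argue as in the three-distance theorem. The map $\tau$ is additive modulo $q$ and injective on $\{0,\dots,N_2\}$. For $1\le k<N_1-1$ we have $\tau(k+1)=\tau(k)+\tau(1)$, because a reduction modulo $q$ would give $\tau(k+1)<\tau(1)$. So $\tau$ is increasing on $\{1,\dots,N_1-1\}$.

Write $N_2=v+l_0N_1$, where $l_0=HN_1/2$. The same reasoning gives
$$\tau(v+lN_1)=\tau(v)+l\,\tau(N_1)\qquad(0\le l\le l_0).$$
Hence marks $1,\dots,v$ precede mark $N_2$.

Suppose that some mark $k$ with $v<k<N_1$ also precedes mark $N_2$. Then for some $1\le l\le l_0$,
$$\tau(v+(l-1)N_1)<\tau(k)<\tau(v+lN_1).$$
The integer $k'=v+lN_1-k$ lies in $[1,N_2]$ and satisfies $\tau(k')<\tau(N_1)$, a contradiction.

So exactly $v$ times in $E_1$ precede mark $N_2$. By (V3), $e=v\in W$. This proves (a). ∎

### Proof of Theorem 2(c)

Fix $e\in W$ and take the numbers $Y_a$ from Proposition 1(b). Constants may now depend on $e$.

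**Step 1: choice of scale.** Let $r/b$ be a continued-fraction convergent of $\theta$ with $b$ large, so that $|\theta-r/b|\le b^{-2}$. By (8), the numbers $|h'(Y_a^{10L})|$ tend to zero, and the ratio of consecutive ones tends to 1. We can therefore choose $a$ with
$$3b^{-2}\le|h'(Y_a^{10L})|\le4b^{-2}.$$
Put $Y=Y_a$, $t_*=Y^{10L}$ and $\omega=\Psi'(t_*)$. Then $b\asymp Y^{5L+1/2}$, so $Y\to\infty$ with $b$. Moreover,
$$2b^{-2}\le|\omega-r/b|\le5b^{-2}.$$

Apply Dirichlet's theorem with the bound $V=Y^{11L/2}\ge2b$. It gives a reduced fraction $p_0/q_0$ with $1\le q_0\le V$ and $|\omega-p_0/q_0|\le1/(q_0V)$. This fraction differs from $r/b$, since $1/(bV)<2b^{-2}$. Hence
$$\frac1{bq_0}\le\Big|\frac{p_0}{q_0}-\frac rb\Big|\le\frac5{b^2}+\frac1{2bq_0},$$
and so $q_0\ge b/10$. Thus
$$Y^{5L}\le q_0\le Y^{11L/2},\qquad|\omega-p_0/q_0|\le Y^{-21L/2}.$$

**Step 2: choice of period.** Let $N_1\asymp Y$ and $N_2\asymp Y^2$ be the integers nearest to $g_1(Y)$ and $g_2(Y)$. Choose integers $p_1,q_1$ with
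$$p_1q_0-p_0q_1=1,\qquad Q/N_1\le q_1<Q/N_1+q_0.$$
Put $p=N_1p_1-p_0$ and $q=N_1q_1-q_0$. Then $pq_1-p_1q=1$ and $pq_0-p_0q=N_1$. Consequently $\gcd(p,q)=1$, and
$$q=Q(1+O(\eta)),\qquad|\omega-p/q|\le Y^{-21L/2}+\frac{N_1}{qq_0}\ll Y^{-21L/2}.$$

**Step 3: choice of starting time.** On $[t_*/2,2t_*]$ we have $\Psi''\asymp Y^{-20L-1}$. So $\Psi'(t_0)=p/q$ at some point
$$t_0=t_*+O(Y^{19L/2+1})=t_*(1+O(\eta)).$$

The function $F(t)=q\Psi(t)-pt$ satisfies $F'(t_0)=0$ and $F''\asymp\lambda:=Y^{-14L-1}$. It therefore increases by at least 1 within distance $O(\lambda^{-1/2})$ to the right of $t_0$. Choose $t_1$ in that range with $F(t_1)\in\mathbb Z$.

We have $q\ll\lambda^{-1/2}\ll\eta t_*$. Hence, throughout $[t_1,t_1+2q]$,
$$Y(t)=Y(1+O(\eta)),\qquad |F'(t)|\ll\lambda^{1/2},\qquad|F(t)-F(t_1)|\ll q\lambda^{1/2}\ll Y^{-L}.$$

Choose an integer $n_0\in[t_1,t_1+q)$ with $pn_0+F(t_1)\equiv0\pmod q$. Then
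$$\Psi(n_0+j)\equiv\frac{pj+O(Y^{-L})}{q}\pmod1\qquad(0\le j\le q).$$
Let $k\equiv pj\pmod q$ with $|k|\le q/2$. By (9), (10) and $X\eta\le\varepsilon/Y$,
$$\begin{aligned}D(n_0+j)&=k+O(\varepsilon/Y)&&\text{if }|k|\le X,\\|D(n_0+j)|&\ge X/3&&\text{otherwise.}\end{aligned}\tag{13}$$

**Step 4: this is an $e$-block.** Define marks and $\tau$ as before. By (13), the only times of $[n_0,n_0+q]$ with $|D|\le3/4$ are the endpoints, and these lie in $A$. The only time in $B$ is mark 1.

Let $(g,\gamma)\in\mathcal T_e$. If $n$ is the mark whose index is nearest to $g(Y)$, then $|D(n)-g(Y(n))|=o(Y^{-\gamma})$ by Proposition 1(b), (11) and (13). At every other time in the interval, this distance exceeds $3/4$. So the interval avoids $C_e$.

**Step 5: its value is $e$.** Modulo $q$ we have $\tau(k)\equiv kq_1$ and $N_1q_1\equiv q_0$. Also $(N_2+1)q_0<q_1$, because $q_1/q_0\gg Y^{L/2-1}$. It follows that
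$$\tau(k+lN_1)=kq_1+lq_0\qquad(0\le k<N_1,\ 0\le l\le N_2).$$
These marks therefore occur in the lexicographic order of $(k,l)$.

By (11) and (13), the sets $E_1,E_2,J_1,J_2$ consist of the same marks as in the preceding proof. Conditions (V1) and (V2) follow. Since $Y$ encodes $e$, mark $N_2$ corresponds to $(k,l)=(e,HN_1/2)$. This gives (V3). ∎

## 4. From predicates to one recurrence

In this section $\zeta=(3+4i)/5=(2+i)/(2-i)$. It is not an algebraic integer, so $\theta$ is irrational. The orbit in Theorem B is $M^ns=(1,o_n)$.

**Proof of Theorem B(2).** Given $e$, intersect $A$, $B$ and $C_e$ with $\{t\ge\max(n^*,e^{30L})\}$. Descriptions of these sets are computable by quantifier elimination. By Theorem 2(b) and (c), the pattern $A,B,A$ occurs if and only if $e\in W$. ∎

We next encode all the predicates in the sign of one polynomial. Write $z=x+iy$ and $Z=Y^\kappa$. Then $t=Z^R$, where $R=10L\cdot3^K$ is odd. A *band* is a set $I=\{\alpha<D<\beta\}$, where $\alpha,\beta\in\mathbb Q[Z,Z^{-1}]$ and $\alpha<\beta$ for large $Z$.

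**Lemma 3.** From a band $I$ one can compute a polynomial $F_I\in\mathbb Z[t,x,y]$ and a threshold beyond which:

- $F_I(o_n)\ne0$, and $D(n)$ equals neither endpoint of the band;
- $F_I(o_n)<0$ if and only if $o_n\in I$.

The degree of $F_I$ is bounded in terms of the exponents of $Z$ occurring in $\alpha$ and $\beta$.

*Proof.* On the cylinder, for $w\ne-1$,
$$(1+\operatorname{Re}w)(D-\alpha)(D-\beta)=Y^{12L}(1-\operatorname{Re}w)-(\alpha+\beta)Y^{6L}\operatorname{Im}w+\alpha\beta(1+\operatorname{Re}w).$$
The right-hand side is positive when $w=-1$. Multiply it by $Y^2+1$, a power of $Z$ and a positive integer to obtain $f\in\mathbb Z[Z,x,y]$. For large $Z$, this polynomial is negative exactly on $I$, and it vanishes exactly where $D\in\{\alpha,\beta\}$.

Define $F_I$ by
$$F_I(Z^R,x,y)=\prod_{\xi^R=1}f(\xi Z,x,y).$$
Since $R$ is odd, the factors with $\xi\ne1$ form complex-conjugate pairs at real arguments. So $F_I$ has the same sign as $f$ wherever $F_I\ne0$.

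It remains to exclude zeros. Substitute $x=(z+z^{-1})/2$ and $y=(z-z^{-1})/(2i)$. Each factor becomes a nonzero element of the integral domain $\mathbb C[Z,z^{\pm1}]$. After multiplication by powers of $2$ and $z$, the product is a nonzero polynomial in $z$ over $\mathbb Z[i][t]$. Let $c(t)$ be its leading coefficient.

If $F_I(o_n)=0$, the rational root theorem in $\mathbb Z[i]$ gives $(2-i)^n\mid c(n)$. This is impossible once $0<|c(n)|<5^{n/2}$, which holds beyond a computable threshold. ∎

**Proof of Theorems A and B(1).** The endpoints in the definitions of our predicates are Laurent polynomials in $Z$. By Lemma 3, at large times the predicates agree with fixed Boolean combinations of finitely many bands $I_1,\dots,I_r$. For large $Y$, these all lie in the band $I_0=\{-X<D<X\}$.

Along the visits to $I_0$ we have $\|\Psi(n)\|\to0$ and $h(n)\to0$, so $\|n\theta\|\to0$. Since $\theta$ is irrational, successive visits to $I_0$ are eventually more than $2r+2$ steps apart.

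Let $\sigma(t,z)=(t-1,\zeta^{-1}z)$. This is an affine map with rational coefficients, and $\sigma(o_n)=o_{n-1}$. Let $P\in\mathbb Z[t,x,y]$ be a positive integer multiple of
$$-F_{I_0}\cdot(F_{I_0}\circ\sigma)\cdot\prod_{j=1}^rF_{I_j}\circ\sigma^{2j+1}.$$
At large times no factor vanishes, and at most one factor is negative. Thus a visit to $I_0$ at time $n$ makes $P$ positive at times $n$ and $n+1$, and at those times $n+2j+1$ for which $o_n\in I_j$. At all other large times $P$ is negative.

Beyond a threshold, it follows that
$$\begin{aligned}o_n\in I_0&\iff P(o_n)>0\text{ and }P(o_{n+1})>0,\\ o_n\in I_j&\iff o_n\in I_0\text{ and }P(o_{n+2j+1})>0.\end{aligned}\tag{14}$$
So beyond that threshold, all our predicates are first-order definable from $<$ and $\{n:P(o_n)>0\}$.

Given $e$, we can now compute a sentence stating that some block beyond this threshold and beyond $n^*$ has value $e$. By Theorem 2(a) and (c), the sentence is true exactly when $e\in W$. Translating it into LTL proves Theorem B(1).

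Take an integer $\delta\ge\deg P$ and put $u_n=5^{\delta n}P(o_n)$. This is an integer sequence with the same signs as $P(o_n)$. It satisfies the recurrence with characteristic polynomial
$$\prod_{k=-\delta}^{\delta}(T-5^\delta\zeta^k)^{\delta+1}\in\mathbb Z[T].\tag{15}$$
The recurrence is non-degenerate because $\zeta$ is not a root of unity. This proves Theorem A(1).

For Theorem A(2), carry out the same construction for $A,B,C_e$, obtaining a polynomial $P_e$. The number of bands and the Boolean combinations do not depend on $e$. The degrees of the $P_e$ have a common bound $\delta$.

We can compute a time $n_e$ beyond all the thresholds used. Indeed, these are fixed constants, the bound $e^{30L}$, and the computable thresholds of Lemma 3. The shifted sequence
$$u^{(e)}_n=5^{\delta(n+n_e)}P_e(o_{n+n_e})$$
satisfies the fixed recurrence (15), and its initial values are computable from $e$.

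By (14), whether an interval is an $e$-block depends only on the signs in that interval and in the next $2r+1$ positions. This dependence is expressed by one first-order formula, independent of $e$. That formula defines a regular language $\Lambda$.

By Theorem 2(b) and (c), the sign sequence of $u^{(e)}$ has no factor in $\Lambda$ if $e\notin W$. If $e\in W$, such factors start at infinitely many positions. Since the occurrence of a factor is semidecidable, Theorem A(2) follows. ∎

## 5. The classification and Markov chains

**Proof of Theorem C.** The implication (1)⇒(2) is immediate.

*(2)⇒(3).* Suppose (3) fails. Then $\mu$ has a repeated root $\rho\ne0$, and a root $\lambda\ne0$ with $\lambda/|\lambda|=e^{2\pi i\theta}$ for an irrational $\theta$.

The span of the orbit is isomorphic to $\mathbb Q[T]/(\mu)$, with $M^ns$ corresponding to $T^n$. The functionals
$$f\mapsto f(\lambda),\qquad f\mapsto f(\rho),\qquad f\mapsto\rho f'(\rho)$$
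are well defined on this quotient. They extend to linear forms $\ell,\ell_0,\ell_1$ with algebraic coefficients that satisfy
$$\ell(M^ns)=\lambda^n,\qquad\ell_0(M^ns)=\rho^n,\qquad\ell_1(M^ns)=n\rho^n.$$
The partial map $\big(\operatorname{Re}(\ell_1/\ell_0),\ \ell/|\ell|\big)$ sends $M^ns$ to $(n,e^{2\pi in\theta})$. It is semialgebraic over $\mathbb Q$, since real algebraic numbers are definable over $\mathbb Q$.

Pull back the sets $A,B,C,E_1,E_2,J_1,J_2$ along this map. By Theorem 2(a) and (c), the resulting orbit structure has an undecidable first-order theory.

*(3)⇒(1).* The predicates are Boolean combinations of sign conditions on finitely many rational polynomials $P_1,\dots,P_r$. For $n\ge d$, each $P_j(M^ns)$ is a rational LRS whose characteristic roots are products of nonzero roots of $\mu$. A finite prefix does not affect decidability of the theory.

Suppose first that the nonzero roots of $\mu$ are simple. Then these $r$ sequences satisfy a common recurrence with a squarefree characteristic polynomial $\chi$, where $\chi(0)\ne0$. Their interleaving satisfies the recurrence given by $\chi(T^r)$, which is again squarefree. By the theorem of [3] quoted in the introduction, its sign sequence has a decidable MSO theory. MSO can define residues modulo $r$, so it interprets the orbit structure in that sign sequence.

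Suppose instead that all nonzero roots have argument in $\pi\mathbb Q$. On each residue class modulo a suitable integer, each sequence is then a real exponential polynomial with positive bases. Its sign on that class is eventually constant. The predicates are therefore ultimately periodic, and the MSO theory is decidable by Büchi's theorem. ∎

**Proof of Corollary D.** We use a standard embedding of linear recurrences into Markov chains; compare [2]. Write the sequence of Theorem A(1) as the first coordinate of $N^nv$, with $N\in\mathbb Z^{k\times k}$ and $v\in\mathbb Z^k$.

Put $d=k+1$ and $\iota(x)=(x,-\sum_jx_j)\in\mathbb Q^d$. Let $\mathbf 1$ be the all-ones vector. Define $\widetilde N$ by $\widetilde N\iota=\iota N$ and $\widetilde N\mathbf 1=0$. For a small rational $\delta>0$, put
$$\Pi=\tfrac1d\mathbf 1\mathbf 1^{\mathsf T}+\delta\widetilde N,\qquad \nu=\tfrac1d\mathbf 1+\delta\,\iota(v).$$
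Then $\Pi$ is doubly stochastic with positive entries, and $\nu$ is a probability vector. Moreover,
$$\Pi^n\nu=\tfrac1d\mathbf 1+\delta^{n+1}\iota(N^nv).$$
So state 1 has probability greater than $1/d$ at time $n$ exactly when $u_n>0$. ∎
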